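\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{convention}{Convention}
\setlist[enumerate]{label=\rm(\roman*)}
\newcommand{\g}{\mathfrak g}
\newcommand{\Ca}{\mathscr C}
\newcommand{\D}{\mathscr D}
\newcommand{\DD}{\mathbb D}
\newcommand{\ko}{\mathbf k}
\newcommand{\KK}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\de}{\mathfrak d}
\newcommand{\rE}{\mathsf E}
\newcommand{\rW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
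\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ep}{\epsilon}
\newcommand{\Rn}{R^{\mathrm{norm}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\pd}{pd}

\title[Root systems classify module categories]{Simply-laced root systems classify the module categories of quantum affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kashiwara, Kim, Oh and Park attached a simply-laced root system to every quantum affine algebra $U_q'(\g)$. They conjectured that it is a complete invariant of the category $\Ca_\g$ of finite-dimensional integrable modules. We prove this conjecture in all types. When two root systems agree, the categories $\Ca_\g$ are monoidally equivalent, and so are the Hernandez--Leclerc categories $\Ca_\g^0$. When they differ, even the principal blocks are inequivalent as linear categories. As applications, we lift the Weyl group symmetries of the root system to monoidal autoequivalences, and we prove Hernandez's analogue of the Kazhdan--Lusztig conjecture in all untwisted types, including $F_4$ and $G_2$.
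\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The finite-dimensional integrable modules over a quantum affine algebra $U_q'(\g)$, with $q$ an indeterminate, form a rigid monoidal category $\Ca_\g$. Most questions about it reduce to the Hernandez--Leclerc subcategory $\Ca_\g^0$. Kashiwara, Kim, Oh and Park \cite{KKOP22} showed that the fundamental modules in $\Ca_\g^0$ give rise to an irreducible simply-laced root system $\Delta_0(\g)$, whose lattice labels the blocks of $\Ca_\g^0$. Several algebras can share one root system:
\[
\begin{array}{c|l}
\Delta_0(\g)&\g\\ \hline
A_N& A_N^{(1)},\quad A_N^{(2)}\ (N\ge2),\quad B_n^{(1)}\ (N=2n-1\ge3)\\
D_N& D_N^{(1)},\ D_N^{(2)},\ C_{N-1}^{(1)};\quad\text{also } D_4^{(3)},\ G_2^{(1)}\text{ if }N=4\\
E_N& E_N^{(1)};\quad\text{also } E_6^{(2)},\ F_4^{(1)}\text{ if }N=6.
\end{array}
\]
In the introduction of \cite{KKOP22} they conjectured that two quantum affine algebras have equivalent module categories exactly when they lie in the same row, with the same $N$.

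The evidence so far is of two kinds. The first concerns the subcategory $\Ca_Q\subset\Ca_\g^0$ attached to a $Q$-datum, which is not stable under duality. Fujita \cite{Fu} in untwisted $ADE$ types, and Naoi \cite{Na} in general, proved that the Schur--Weyl duality functor of \cite{KKK} identifies $\Ca_Q$ with a module category over quiver Hecke algebras. Thus $\Ca_Q$ depends only on $\Delta_0(\g)$. The second concerns the Grothendieck ring of the whole of $\Ca_\g^0$. Isomorphisms respecting simple classes were obtained between types $A$ and $B$ in \cite{KKO}, and between twisted and untwisted types by Negu\c{t} and Wang \cite{NW} (see also \cite{FQ}). Fujita, Hernandez, Oh and Oya \cite{FHOO} constructed isomorphisms between quantum Grothendieck rings in all untwisted types. We know of no earlier equivalence between the categories $\Ca_\g^0$ of two different types.

In this paper we prove the conjecture. The equivalences are monoidal, while the converse needs no monoidal structure.

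\begin{mainthm}
For affine Kac--Moody algebras $\g$ and $\g'$ of arbitrary types, the following are equivalent.
\begin{enumerate}[label=\rm(\alph*)]
\item $\Delta_0(\g)\simeq\Delta_0(\g')$.
\item $\Ca_\g\simeq\Ca_{\g'}$ as linear monoidal categories.
\item $\Ca^0_\g\simeq\Ca^0_{\g'}$ as linear monoidal categories.
\item $\Ca_\g\simeq\Ca_{\g'}$ as linear categories.
\item $\Ca^0_\g\simeq\Ca^0_{\g'}$ as linear categories.
\end{enumerate}
\end{mainthm}

We show in fact that the rigid category generated by any strong duality datum depends only on its Cartan matrix (Theorem \ref{thm:equiv}), and that the principal block alone determines $\Delta_0(\g)$ (Theorem \ref{thm:converse}). There are two further consequences.
\begin{enumerate}
\item The reflections of a complete duality datum are induced by monoidal autoequivalences of $\Ca_\g^0$ (Corollary \ref{cor:refl}). The existence of such functors was conjectured in \cite{KKOP21}. We do not prove that they satisfy the braid relations as functors.
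\item Hernandez's conjecture \cite[Conjecture 7.3]{He} on simple $(q,t)$-characters holds in every untwisted type (Corollary \ref{cor:KL}). It was known in types $ADE$ \cite{Nak}, $B$ \cite{FHOO} and $C$ \cite{FQ}. To our knowledge it is new in types $F_4$ and $G_2$.
\end{enumerate}

We now describe the method. The equivalences need not preserve dimensions, so we do not look for a map between the algebras. Given two strong duality data $\DD$ and $\DD'$, we study families of linear maps between tensor products of their affinizations which commute with R-matrices and evaluations. We call such families intertwiners. The key fact is that intertwiners can be built by induction on the number of tensor factors (Theorem \ref{thm:ext}). For $\DD=\DD'$ this shows, together with a vanishing lemma, that the category generated by $\DD$ is the category of modules over the algebra of intertwiners. For general $\DD'$ it shows that a certain Hopf--Galois object is non-zero, which gives the equivalence. For the converse, we read off the root system from the way modules in the principal block deform.

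The passage from Hopf--Galois objects to monoidal equivalences is due to Schauenburg \cite{Sch}, and we use it in the form given by Bichon \cite{Bi}. The quiver Hecke algebra action on tensor products and its projectivity come from \cite{KKK}. Filtrations similar to ours appear in \cite{Na} for $\Ca_Q$ and in \cite{RV} for universal Hopf algebras. A related category, obtained by adjoining duals to quiver Hecke categories, is studied in \cite{Qu}.

Section \ref{sec:pre} collects the results that we quote. Section \ref{sec:int} introduces intertwiners and states Theorem \ref{thm:ext}. Section \ref{sec:eq} constructs the equivalences and gives the applications, and Section \ref{sec:conv} proves the converse. The proof of Theorem \ref{thm:ext} occupies Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:pre}

\begin{convention}
The base field $\ko$ is the algebraic closure of $\mathbb C(q)$, and all equivalences are $\ko$-linear. We write $\delta(P)\in\{0,1\}$ for the truth value of $P$. Unless stated otherwise, $\Ext$ is computed in $\Ca_\g$. Statements of \cite{KKOP22} are numbered as in the arXiv version.
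\end{convention}

\subsection{Modules and R-matrices}
For this subsection see \cite[Sections 1, 2]{KKOP22} and the references there. Put $U=U_q'(\g)$. For a module $M$ and an invertible scalar $z$, the module $M_z$ is obtained by letting $e_0,f_0$ act as $ze_0,z^{-1}f_0$. The right dual $\D M$ comes with maps $M\otimes\D M\to\one$ and $\one\to\D M\otimes M$. We have $\D^2M\simeq M_{\tilde p}$ for a positive power $\tilde p$ of $q$, and
\begin{equation}\label{eq:adj}
\begin{aligned}
\Ext^i(M\otimes N,\one)&\simeq\Ext^i(N,\D M),\\
\Ext^i(M,N)&\simeq\Ext^i(M\otimes\D N,\one).
\end{aligned}
\end{equation}

Let $\sigma(\g)$ be the set of isomorphism classes of fundamental modules $V(\varpi_i)_\lambda$, $\lambda\in\ko^\times$. Simple modules are classified by their affine highest weights, which are finite multisets in $\sigma(\g)$. Join two elements of $\sigma(\g)$ when their tensor product is not simple. The connected components are countable, and they are the spectral shifts of one component $\sigma_0(\g)$. For a union $\sigma$ of components, let $\Ca_\sigma$ consist of the modules whose composition factors have affine highest weights in $\sigma$. Its Grothendieck ring is the polynomial ring on the classes of the elements of $\sigma$. The cases $\sigma=\sigma(\g)$ and $\sigma=\sigma_0(\g)$ give $\Ca_\g$ and $\Ca_\g^0$.

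For simple $M$ and $N$, the $U$-linear maps $M_{z_1}\otimes N_{z_2}\to N_{z_2}\otimes M_{z_1}$ over $\ko(z_1/z_2)$ form a line, spanned by the normalized R-matrix $\Rn_{M,N}$. These maps satisfy the Yang--Baxter equation, and $\Rn_{N,M}$ is inverse to $\Rn_{M,N}$. The integer $\de(M,N)$ is the sum of the orders of the poles of $\Rn_{M,N}$ and $\Rn_{N,M}$ at $z_1=z_2$. It is unchanged if we apply $\D$, or one spectral shift, to both modules. It vanishes if $M$ and $N$ belong to different components.

Suppose that $M$ is real, that is, $M\otimes M$ is simple. Then $\de(M,M)=0$, and $\Rn_{M,M}$ is the identity at $z_1=z_2$. Moreover, for simple $N$, the head $M\nabla N$ of $M\otimes N$ is simple and is the image of a homomorphism $M\otimes N\to N\otimes M$ \cite{KKKO}.

\subsection{Root systems and blocks}
In \cite{KKOP22}, each simple module $S$ is given an element $\rE(S)$ of a lattice $\rW$, on which
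\[
(\rE(M),\rE(N))=-\sum_{k\in\Z}(-1)^k\de(M,\D^kN)
\]
defines a symmetric form. Every composition factor $S$ of $M\otimes N$ has $\rE(S)=\rE(M)+\rE(N)$.

\begin{theorem}[{\cite[Theorems 3.6, 4.10, 4.14, Corollary 3.7]{KKOP22}}]\label{thm:KKOP}\leavevmode
\begin{enumerate}
\item The set $\Delta_0(\g)=\rE(\sigma_0(\g))$ is a root system of the type listed in the introduction. Let $\rW_0$ be its lattice. Then $\rW$ is the orthogonal direct sum of copies of $\rW_0$, one for each component of $\sigma(\g)$, and spectral shifts permute the summands as they permute the components.
\item Two simple modules in $\Ca_\sigma$ lie in the same block of $\Ca_\sigma$ if and only if $\rE$ takes the same value on them.
\end{enumerate}
\end{theorem}

Part (ii) is stated there for $\sigma(\g)$ and $\sigma_0(\g)$. Its proof links two modules through tensor products of fundamental modules from the components in which they occur, so it applies to every $\sigma$.

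\subsection{Duality data}
Let $\mathsf C=(c_{ij})_{i,j\in J}$ be a direct sum of Cartan matrices of type $ADE$. We allow infinitely many summands. Following \cite{KKOP24}, a \emph{strong duality datum} of type $\mathsf C$ is a family $\DD=\{L_i\}_{i\in J}$ of real simple modules in $\Ca_\g$ with
\[
\de(L_i,\D^kL_i)=\delta(k=\pm1),\qquad \de(L_i,\D^kL_j)=-\delta(k=0)c_{ij}\quad(i\ne j).
\]
Thus $(\rE(L_i),\rE(L_j))=c_{ij}$. Let $\Ca[\DD]$ be the smallest full subcategory which contains $\one$ and all $\D^kL_i$, and is closed under tensor products, subquotients and extensions.

\begin{theorem}[\cite{KKOP24}]\label{thm:PBW}\leavevmode
\begin{enumerate}
\item For finite $J$, the Schur--Weyl duality functor $\cF_\DD$ from finite-dimensional graded modules over the quiver Hecke algebra of $\mathsf C$ to $\Ca_\g$ is exact and monoidal. It sends simple modules to simple modules, and $L(i)$ to $L_i$.
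\item Every $Q$-datum for $\g$ gives a complete duality datum $\DD_Q$. Every complete duality datum $\DD$ is a strong duality datum of type $\Delta_0(\g)$ with $\Ca[\DD]=\Ca_\g^0$.
\item If $\DD$ is complete, so is its reflection $\mathscr S_i\DD$. Its $j$-th member is $\D L_i$, $L_i\nabla L_j$ or $L_j$, according as $c_{ij}$ is $2$, $-1$ or $0$.
\end{enumerate}
\end{theorem}

We use no property of completeness other than these.

\subsection{Hopf--Galois objects}
Let $\cA$ be a small rigid monoidal category, and let $\omega,\omega'$ be monoidal functors from $\cA$ to finite-dimensional vector spaces. Let $C(\omega,\omega')$ be the vector space representing $X\mapsto\Nat(\omega,\omega'\otimes X)$. Its linear dual is $\Nat(\omega,\omega')$. The spaces $C=C(\omega,\omega)$ and $C'=C(\omega',\omega')$ are Hopf algebras. The values of $\omega$ are $C$-comodules, and every finite-dimensional $C$-comodule is a subquotient of a direct sum of them.

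\begin{theorem}[{\cite[Theorem 1.2, Proposition 1.5]{Bi}, \cite[Theorem 5.5]{Sch}}]\label{thm:HG}
If $Z=C(\omega',\omega)$ and $C(\omega,\omega')$ are non-zero, then $Z$ is a $C$-$C'$-bi-Galois object. The cotensor product $-\,\square_C\,Z$ is then a monoidal equivalence between the categories of finite-dimensional comodules over $C$ and over $C'$.
\end{theorem}

This equivalence sends $\omega(X)$ to $\omega'(X)$. Indeed, the universal map $\omega'(X)\to\omega(X)\,\square_C\,Z$ is a monoidal transformation, and so it is invertible by rigidity.

\section{Intertwiners for pairs of duality data}\label{sec:int}

Let $\DD$ be a strong duality datum of type $\mathsf C$, and fix a total order on $J$. A \emph{letter} is a pair $a=(i,k)\in J\times\Z$, and $k$ is its \emph{level}. Put $a^+=(i,k+1)$ and $L_a=\D^kL_i$. The integer $\de_{ab}=\de(L_a,L_b)$ equals $1$ if $\{a,b\}=\{c,c^+\}$ for some $c$, or if $a$ and $b$ are adjacent vertices of the same level. Otherwise it is $0$. Let
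\[
\ep_a\colon L_a\otimes L_{a^+}\to\one,\qquad \eta_a\colon\one\to L_{a^+}\otimes L_a
\]
be the duality maps.

Write $L_a(x)$ for $L_a\otimes\ko[[x]]$ with spectral parameter $e^x$. For a word $w=(a_1,\dots,a_n)$, put
\[
\cO_n=\ko[[x_1,\dots,x_n]],\qquad L_w=L_{a_1}\otimes\cdots\otimes L_{a_n},\qquad V_w=L_w\otimes\cO_n.
\]
We regard $V_w$ as the completed tensor product of the $L_{a_s}(x_s)$. A word is \emph{increasing} (resp.\ \emph{decreasing}) if its levels weakly increase (resp.\ decrease).

By an R-matrix for $(a,b)$ we mean a non-zero $U$-linear map
\[
L_a(x_1)\otimes L_b(x_2)\to L_b(x_2)\otimes L_a(x_1)
\]
with entries in $\ko((u))$, where $u=x_1-x_2$. It is a scalar multiple of $\Rn$. Its \emph{order} is the least order at $u=0$ of its entries.

\begin{lemma}\label{lem:R}
There are R-matrices $R_{ab}$ with the following properties.
\begin{enumerate}[label=\rm(R\arabic*)]
\item They satisfy the Yang--Baxter equation, and $R_{ba}$ is inverse to $R_{ab}$.
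\item $(\ep_a\otimes1)(1\otimes R_{ca^+})=(1\otimes\ep_a)(R_{ac}\otimes1)$ on $L_a(x)\otimes L_c(y)\otimes L_{a^+}(x)$.
\item $R_{aa}$ and $R_{aa^+}$ are regular at $u=0$, with values $\mathrm{id}$ and $\eta_a\ep_a$.
\item The order $o_{ab}$ of $R_{ab}$ depends only on $\mathsf C$ and on the total order of $J$, and $o_{ab}+o_{ba}=-\de_{ab}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Yang--Baxter equation holds for any choice of scalars. Let $\iota$ denote inversion. Let $\rho$ send an R-matrix for $(a,c)$ to the R-matrix for $(c,a^+)$ determined by (R2). Then $\rho$ is a partial transposition, so it is bijective and preserves the order. The map $\iota$ changes the order $o$ into $-o-\de_{ac}$.

The square $\rho^2$ is the functor $\D$ applied to a morphism, so it commutes with $\iota$. Hence $\mu_1=\iota\rho$ and $\mu_2=\rho\iota$ commute, and $\iota\mu_1\iota=\mu_2$. They raise the level of the first and of the second letter, respectively.

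In level $0$, take $\Rn$ for $i=j$, any R-matrix of order $0$ for $i<j$, and its inverse for $i>j$. Put
\[
R_{(i,k),(j,l)}=\mu_1^k\mu_2^lR_{(i,0),(j,0)}.
\]
This family is stable under $\iota$ and under $\rho=\mu_2\iota$, which gives (R1) and (R2). Property (R4) follows from the effect of $\iota$ and $\rho$ on orders. Finally, $R_{aa}$ is an iterated dual of $\Rn_{L_i,L_i}$, we have $R_{aa^+}=\rho R_{aa}$, and $\rho(\mathrm{id})=\eta_a\ep_a$. This gives (R3).
\end{proof}

Put $r_{ab}=u^{-o_{ab}}R_{ab}$. It is regular, and it is invertible when $\de_{ab}=0$. We have $o_{aa^+}=0$ and $o_{a^+a}=-1$. So a vector $v$ lies in the image of $r_{a^+a}$ if and only if $R_{aa^+}v$ is divisible by $u$. By (R3), the sequence
\begin{equation}\label{eq:ses}
0\to V_{(a^+,a)}\xrightarrow{\ r_{a^+a}\ }V_{(a,a^+)}\xrightarrow{\ \ep_a\ }\cO_2/(x_1-x_2)\to0
\end{equation}
is therefore exact.

For a word $w$, let $sw$ be the word with the letters in positions $s$ and $s+1$ exchanged. Let $R_s\colon V_w\to V_{sw}[(x_s-x_{s+1})^{-1}]$ be the R-matrix acting in these positions. It exchanges the variables $x_s$ and $x_{s+1}$. If $a_{s+1}=a_s^+$, let $\hat w$ be the word with these two letters deleted. Evaluation then gives
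\[
\ep_s\colon V_w\to L_{\hat w}\otimes\cO_n/(x_s-x_{s+1}).
\]

Now let $\DD'$ be a strong duality datum in $\Ca_{\g'}$ of the same type $\mathsf C$. The objects attached to it carry a prime. By (R4), $o'_{ab}=o_{ab}$.

\begin{definition}
Let $\cH_n(\DD,\DD')$ be the space of families of $\cO_{|w|}$-linear maps $f_w\colon V_w\to V'_w$, indexed by the words of length $|w|\le n$, such that
\begin{enumerate}[label=\rm(H\arabic*)]
\item $R'_sf_w=f_{sw}R_s$ for all $s$;
\item $\ep'_sf_w=f_{\hat w}\ep_s$ whenever $a_{s+1}=a_s^+$.
\end{enumerate}
In (H2), the matrix $f_{\hat w}$ is written in the variables other than $x_s$ and $x_{s+1}$. An \emph{intertwiner} is an element of $\cH(\DD,\DD')=\varprojlim\cH_n(\DD,\DD')$.
\end{definition}

The maps $f_w$ are not required to be $U$-linear. We give these spaces the linearly compact topology coming from the adic topologies of the $V_w$. Note that $\cH_0=\ko$, and that $\cH_n(\DD,\DD)$ is an algebra acting on each $V_w$ with $|w|\le n$. The following theorem is proved in Section \ref{sec:proof}.

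\begin{theorem}\label{thm:ext}
Let $n\ge1$.
\begin{enumerate}
\item The restriction $\cH_n(\DD,\DD')\to\cH_{n-1}(\DD,\DD')$ is surjective. In particular, $\cH(\DD,\DD')\neq0$.
\item Let $\DD'=\DD$, and let $I_n$ be the kernel of this restriction. As a topological left $\cH_n$-module, $I_n$ is a product of direct summands of finite direct sums of modules $V_w$, with $w$ decreasing of length $n$.
\end{enumerate}
\end{theorem}

\section{Equivalences associated with duality data}\label{sec:eq}

\subsection{A vanishing lemma}

\begin{lemma}\label{lem:van}
If $w$ is a non-empty decreasing word, then $\Ext^i(L_w,\one)=0$ for $i=0,1$.
\end{lemma}

\begin{proof}
Write $L_w=L_a\otimes B$, where $a$ is the first letter. For $k\ge0$, the module $\D^{2k+2}L_a$ lies at least two levels above every factor of $B$, so it commutes with $B$. By \eqref{eq:adj},
\begin{align*}
\Ext^i(\D^{2k}L_a\otimes B,\one)&\simeq\Ext^i(B,\D^{2k+1}L_a)\\
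&\simeq\Ext^i(B\otimes\D^{2k+2}L_a,\one)\simeq\Ext^i(\D^{2k+2}L_a\otimes B,\one).
\end{align*}
Hence, with $M=\D L_a$,
\[
\Ext^i(L_w,\one)\simeq\Ext^i(B,M_{\tilde p^k})\qquad\text{for every }k\ge0.
\]
It suffices to show that $\Ext^i(B,M_\lambda)=0$ for all but finitely many $\lambda\in\ko^\times$.

These two groups are computed by a complex $C^0\to C^1\to C^2$ of finite-dimensional spaces. Here $C^0$ consists of the weight-preserving linear maps $B\to M$. The space $C^1$ consists of the possible off-diagonal blocks of the generators $e_j,f_j$ on $M\oplus B$. The map to $C^2$ records the finitely many defining relations of $U$. The differentials are Laurent polynomials in $\lambda$. By semicontinuity, it is enough to find one $\lambda$ for which both groups vanish.

Since $(\rE(M),\rE(M))=2$, we have $\rE(M)\ne0$. By Theorem \ref{thm:KKOP}(i), $\rE(M_\lambda)$ is not constant in $\lambda$. The module $B$ lies in a single block, so some $M_\lambda$ lies in a different one.
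\end{proof}

\subsection{The fibre functors}
Put $L_a^{(m)}=L_a(x)/x^mL_a(x)$ for $m\ge1$. Consider the following homomorphisms in $\Ca_\g$:
\begin{itemize}
\item multiplication by $x$ on $L_a^{(m)}$, and the projection $L_a^{(m+1)}\to L_a^{(m)}$;
\item $r_{ab}\colon L_a^{(m)}\otimes L_b^{(l)}\to L_b^{(l)}\otimes L_a^{(m)}$;
\item $\mathrm{ev}\colon L_a^{(m)}\otimes L_{a^+}^{(m)}\to\one$, which applies $\ep_a$, sets $x_1=x_2=x$, and takes the coefficient of $x^{m-1}$;
\item $\mathrm{coev}\colon\one\to L_{a^+}^{(m)}\otimes L_a^{(m)}$, given by $1\mapsto\eta_a(1)\sum_{j=0}^{m-1}x_1^jx_2^{m-1-j}$.
\end{itemize}
The last map is $U$-linear because $x_1-x_2$ kills the sum modulo $(x_1^m,x_2^m)$. The maps $\mathrm{ev}$ and $\mathrm{coev}$ make $L_{a^+}^{(m)}$ a right dual of $L_a^{(m)}$.

Let $\cA$ be the following monoidal category. Its objects are the finite sequences of pairs $(a,m)$. Its morphisms are generated, under linear combination, composition and tensor product, by the pairs formed by a map in the list and the same map for $\DD'$. Then $\cA$ is rigid. The two projections give monoidal functors $\omega,\omega'$ to vector spaces, with $\omega(a,m)=L_a^{(m)}$ and $\omega'(a,m)=L_a'^{(m)}$.

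\begin{lemma}\label{lem:nat}
We have $\Nat(\omega,\omega')=\cH(\DD,\DD')$. The same holds for the other three ordered pairs formed from $\omega$ and $\omega'$.
\end{lemma}

\begin{proof}
A family commuting with the maps of the first kind is the same as a family of $\cO_{|w|}$-linear maps $f_w$. Commuting with the $r_{ab}$ is equivalent to (H1), since $o_{ab}=o'_{ab}$. Commuting with $\mathrm{ev}$ for all $m$ is equivalent to (H2).

Commuting with $\mathrm{coev}$ then follows. Indeed, if $a_{s+1}=a_s^+$, then (R3), (H1) and (H2) give, modulo $x_s-x_{s+1}$,
\[
f_{sw}\,\eta\,\ep_s=\eta'\ep'_sf_w=\eta'f_{\hat w}\,\ep_s,
\]
and $\ep_s$ is surjective.
\end{proof}

Write $\cH=\cH(\DD,\DD)$ and $\cH_n=\cH_n(\DD,\DD)$. Let $\cM$ be the rigid category of finite-dimensional $C(\omega,\omega)$-comodules. By Lemma \ref{lem:nat}, these are the finite-dimensional continuous $\cH$-modules. The action of $U$ on the values of $\omega$ gives a homomorphism $U\to\cH$ compatible with tensor products. Restriction is thus a faithful exact monoidal functor $\cM\to\Ca[\DD]$.

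\begin{proposition}\label{prop:rec}
The restriction functor $\cM\to\Ca[\DD]$ is an equivalence.
\end{proposition}

\begin{proof}
For a pro-object $P=\varprojlim P_j$ of $\Ca_\g$, put $h^i(P)=\varinjlim\Ext^i(P_j,\one)$. These are the Ext groups of the category of pro-objects.

The quotients of $V_w$ by the powers of the maximal ideal of $\cO_{|w|}$ are filtered by copies of $L_w$. So Lemma \ref{lem:van} and Theorem \ref{thm:ext}(ii) give $h^0(I_n)=h^1(I_n)=0$ for $n\ge1$. Also $\cH_0=\one$, and $\Ext^1(\one,\one)=0$ for weight reasons. Theorem \ref{thm:ext}(i) and induction on $n$ now give
\begin{equation}\label{eq:h}
h^0(\cH)=\ko\cdot(\cH\to\cH_0),\qquad h^1(\cH)=0.
\end{equation}

\emph{Step 1: the functor is full.}
Let $M\in\cM$, and choose a continuous $\cH$-linear surjection $\cH^{\oplus r}\to M$. By \eqref{eq:h}, any $U$-linear map $M\to\one$ becomes $\cH$-linear on $\cH^{\oplus r}$. Hence it is $\cH$-linear. The case of an arbitrary target follows by rigidity.

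\emph{Step 2: a simple object $Y$ of $\cM$ is simple over $U$.}
By continuity, $Y$ is an $\cH_n$-module for some $n$. We use induction on the least such $n$. If $n=0$, then $Y=\one$. Otherwise $I_nY\ne0$, so $Y$ is a quotient of $I_n$. By Theorem \ref{thm:ext}(ii) it is a quotient of some $V_w$ with $|w|=n$, and hence of $L_w$.

Write $L_w=L_a\otimes B$. Then $Y$ is a quotient of $L_a\otimes Y_1$ for some composition factor $Y_1$ of $B$ in $\cM$. As $B$ is an $\cH_{n-1}$-module, $Y_1$ is simple over $U$ by induction. So $L_a\otimes Y_1$ has a simple head $S$ over $U$, and $Y$ maps onto $S$. The module $S$ is the image of a $U$-linear map $L_a\otimes Y_1\to Y_1\otimes L_a$. By Step 1, it is an object of $\cM$, and $Y\to S$ is $\cH$-linear. Therefore $Y\simeq S$.

\emph{Step 3: the essential image is closed under subquotients.}
Let $M\in\cM$. By Step 2, every simple $U$-submodule of $M$ is isomorphic to an object of $\cM$. By Step 1 it is an $\cH$-submodule. Induction on the length shows that every $U$-submodule is an $\cH$-submodule.

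\emph{Step 4: the essential image is closed under extensions.}
Let $0\to N\to X\to M\to0$ be exact in $\Ca_\g$, with $M,N\in\cM$ non-zero. Suppose first that $N=\one$. By \eqref{eq:h}, the extension splits after pull-back to some finite-dimensional $\cH$-module quotient $M_1$ of $\cH^{\oplus r}$ which maps onto $M$. Then $X$ is a quotient of $M_1\oplus\one$, and Step 3 applies.

In general, \eqref{eq:adj} turns $X$ into an extension $Y$ of $M\otimes\D N$ by $\one$. The module $X$ is the pull-back of $Y\otimes N$ along the monomorphism $M\to M\otimes\D N\otimes N$. So $X\subset Y\otimes N$, and Step 3 applies again.

The essential image contains $\one$ and all $L_a$, and is closed under tensor products. Hence it is $\Ca[\DD]$.
\end{proof}

\subsection{The equivalences}

\begin{theorem}\label{thm:equiv}
Let $\DD$ in $\Ca_\g$ and $\DD'$ in $\Ca_{\g'}$ be strong duality data of the same type. There is a monoidal equivalence
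\[
\Phi\colon\Ca[\DD]\xrightarrow{\ \sim\ }\Ca[\DD']\qquad\text{with }\Phi(L_i)\simeq L_i'\text{ for all }i\in J.
\]
If $J$ is finite, then $\Phi(\cF_\DD(S))\simeq\cF_{\DD'}(S)$ for every simple module $S$ over the quiver Hecke algebra.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:nat} and Theorem \ref{thm:ext}(i), the spaces $C(\omega,\omega')$ and $C(\omega',\omega)$ are non-zero. Theorem \ref{thm:HG} and Proposition \ref{prop:rec} give $\Phi$.

A non-trivial simple module $S$ is a quotient of a convolution $L(i)\circ S_1$ with $S_1$ simple. By Theorem \ref{thm:PBW}(i), $\cF_\DD(S)\simeq L_i\nabla\cF_\DD(S_1)$, and likewise for $\DD'$. The last assertion follows by induction on the height of the weight of $S$.
\end{proof}

\begin{corollary}\label{cor:if}
If $\Delta_0(\g)\simeq\Delta_0(\g')$, then $\Ca_\g^0\simeq\Ca_{\g'}^0$ and $\Ca_\g\simeq\Ca_{\g'}$ as monoidal categories.
\end{corollary}

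\begin{proof}
For the first equivalence, apply Theorem \ref{thm:equiv} to data $\DD_Q$ and $\DD_{Q'}$. For the second, take one spectral shift of $\DD_Q$ in each component of $\sigma(\g)$. Their union is a strong duality datum which generates $\Ca_\g$. Each component is countable, so the set of components has the cardinality of the continuum. The same holds for $\g'$, so the two unions have the same type.
\end{proof}

\begin{corollary}\label{cor:refl}
Let $\DD$ be a complete duality datum in $\Ca_\g^0$. For each $i\in J$ there is a monoidal autoequivalence $\mathcal T_i$ of $\Ca_\g^0$ which carries $\DD$ to $\mathscr S_i\DD$. Every automorphism of $\Delta_0(\g)$ is induced by a monoidal autoequivalence of $\Ca_\g^0$. In particular, blocks whose labels lie in one orbit of $\operatorname{Aut}\Delta_0(\g)$ are equivalent.
\end{corollary}

\begin{proof}
Theorems \ref{thm:PBW}(iii) and \ref{thm:equiv} give $\mathcal T_i$. Every simple module is a composition factor of some $L_w$. So $\mathcal T_i$ acts on the labels of the blocks by the linear map $\rE(L_j)\mapsto\rE(L_j)-c_{ij}\rE(L_i)$, which is a simple reflection. To realize a diagram automorphism, apply Theorem \ref{thm:equiv} to $\DD$ and its relabelling.
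\end{proof}

For untwisted $\g$, let $K_t(\Ca_\g^0)$ be the quantum Grothendieck ring. Let $L_t(m)$ be the element of its canonical basis attached to the simple module $L(m)$ \cite{He}. The next argument is the one used in \cite{FHOO} for type $B$, with Theorem \ref{thm:equiv} in place of \cite{KKO}.

\begin{corollary}\label{cor:KL}
For every untwisted $\g$ and every simple module $L(m)$ in $\Ca_\g^0$, the element $L_t(m)$ specializes to $[L(m)]$ at $t=1$.
\end{corollary}

\begin{proof}
Let $\g'$ be the untwisted algebra of type $ADE$ with $\Delta_0(\g')\simeq\Delta_0(\g)$, and choose $Q$-data $Q,Q'$. We use two results of \cite[Sections 8, 10]{FHOO}.
\begin{itemize}
\item There is an isomorphism $\theta_Q$ from the quantum unipotent coordinate ring of type $\Delta_0(\g)$ to $K_t(\Ca_Q)$. At $t=1$ it is the isomorphism induced by $\cF_{\DD_Q}$. The same holds for $Q'$.
\item The map $\theta_Q\theta_{Q'}^{-1}$ extends to a ring isomorphism $\Psi\colon K_t(\Ca_{\g'}^0)\to K_t(\Ca_\g^0)$. It commutes with the automorphisms lifting $\D$, and it is a bijection on canonical bases.
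\end{itemize}
Let $\Phi\colon\Ca^0_{\g'}\to\Ca^0_\g$ be the equivalence attached to $\DD_{Q'}$ and $\DD_Q$. By Theorem \ref{thm:equiv}, the ring homomorphisms $[\Phi]$ and $\Psi|_{t=1}$ agree on $K(\Ca_{Q'})$. Both commute with $\D$, and every fundamental module in $\Ca_{\g'}^0$ lies in some $\D^k\Ca_{Q'}$. Hence $[\Phi]=\Psi|_{t=1}$.

The assertion holds for $\g'$ by \cite{Nak}. So $L_t(m)$ specializes to the class of a simple module. By unitriangularity with respect to the standard basis, this module is $L(m)$.
\end{proof}

\section{The root system of the principal block}\label{sec:conv}

In this section $\sigma$ is $\sigma(\g)$ or $\sigma_0(\g)$, and $\cB$ is the block of $\Ca_\sigma$ containing $\one$. The set $\mathsf R=\rE(\sigma)$ is a direct sum of copies of $\Delta_0(\g)$. The Grothendieck ring $K=K(\Ca_\sigma)$ is graded by $\Z\mathsf R$, and $K_0=K(\cB)$. It is a polynomial ring, and the degrees of its variables are exactly the elements of $\mathsf R$.

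\begin{lemma}\label{lem:unit}
The only simple module $S$ with $\Ext^1(S,S)=0$ is $\one$.
\end{lemma}

\begin{proof}
Suppose that the self-extension $S(x)/x^2S(x)$ splits. Then there is a weight-preserving operator $d$ on $S$ with $[d,e_j]=\delta(j=0)e_j$ and $[d,f_j]=-\delta(j=0)f_j$. Its generalized eigenspaces give a $\Z$-grading of $S$ in which $e_0,f_0$ have degrees $1,-1$ and the other generators have degree $0$. Hence $S_\lambda\simeq S$ for all $\lambda\in\ko^\times$. So the affine highest weight of $S$ is empty.
\end{proof}

Let $\mathcal G$ be the following set of subgroups of $K_0$:
\[
\mathcal G=\{K_{\beta_1}\cdots K_{\beta_m}\mid m\ge1,\ \beta_j\in\Z\mathsf R,\ \beta_1+\dots+\beta_m=0\}.
\]

\begin{proposition}\label{prop:G}
The pair $(K_0,\mathcal G)$ depends only on the linear category $\cB$.
\end{proposition}

\begin{proof}
Let $\KK=\bigcup_N\ko((\hbar^{1/N}))$, and let $\mathfrak n$ be the set of its elements of positive valuation. The fields $\KK$ and $\ko$ are algebraically closed and have the cardinality of the continuum. So they are isomorphic over $\overline{\mathbb Q(q)}$, over which $U$ and the $V(\varpi_i)$ are defined. The results of Section \ref{sec:pre} therefore hold over $\KK$.

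By a \emph{lattice} we mean a $U$-module $M^\circ$, free of finite rank over some $\ko[[\hbar^{1/N}]]$, which is the sum of its weight spaces. Let $\widetilde\cB$ be the category of $\KK\otimes U$-modules $\KK\otimes M^\circ$ whose reduction $M^\circ/\hbar^{1/N}M^\circ$ lies in $\cB$. As usual, the class of the reduction does not depend on the lattice. This defines $\mathrm{sp}\colon K(\widetilde\cB)\to K_0$.

Such a lattice is the same as a compatible system of objects of $\cB$ with flat actions of the rings $\ko[\hbar^{1/N}]/(\hbar^m)$. Morphisms in $\widetilde\cB$ arise from morphisms of such systems by extension of scalars. So $\widetilde\cB$ and $\mathrm{sp}$ depend only on $\cB$. It remains to show that $\mathcal G$ is the set of images under $\mathrm{sp}$ of the Grothendieck groups of the blocks of $\widetilde\cB$.

The category $\widetilde\cB$ is closed under subquotients. It is also closed under extensions: since $U$ is finitely generated, the off-diagonal part of an extension becomes integral after rescaling by a power of $\hbar$.

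Let $S$ be a simple $\KK\otimes U$-module which has a lattice. The coefficients of its Drinfeld polynomials, and of their normalized reciprocals, are eigenvalues of elements of $U$ on the extremal vector \cite{CP95,CP98}. Hence they are integral, and the spectral parameters of $S$ are units. The affine highest weight of $S$ thus consists of modules $V(\varpi_{i_s})_{\lambda_se^{x_s}}$ with $\lambda_s\in\ko^\times$ and $x_s\in\mathfrak n$.

Conversely, a tensor product of such modules has a lattice with reduction $\bigotimes_sV(\varpi_{i_s})_{\lambda_s}$. The reduction of $S$ is made of composition factors of this product, and includes the one of highest weight. So $S\in\widetilde\cB$ if and only if all $V(\varpi_{i_s})_{\lambda_s}$ lie in $\sigma$ and their degrees add up to $0$.

The shifts of $\sigma$ by the elements $e^x$, $x\in\mathfrak n$, are pairwise disjoint unions of components over $\KK$. By Theorem \ref{thm:KKOP}, the blocks of $\widetilde\cB$ are labelled by the finitely supported families $(\beta_x)_{x\in\mathfrak n}$ in $\Z\mathsf R$ with sum $0$. The Grothendieck group of such a block is spanned by the monomials whose part at $x$ has degree $\beta_x$ for each $x$. Its image under $\mathrm{sp}$ is the product of the $K_{\beta_x}$.
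\end{proof}

\begin{theorem}\label{thm:converse}
The linear category $\cB$ determines the type of $\Delta_0(\g)$.
\end{theorem}

\begin{proof}
We recover the type from $(K_0,\mathcal G)$. Every member of $\mathcal G$ is spanned by monomials. Call a member \emph{proper} if it is not $K_0$. Proper members are spanned by non-constant monomials. For $\alpha\in\mathsf R$, put $G_\alpha=K_\alpha K_{-\alpha}$.

Every non-constant monomial of degree $0$ lies in some $G_\alpha$. A product of two variables of degrees $\alpha$ and $-\alpha$ lies in no proper member other than $G_\alpha$. Hence the $G_\alpha$, for $\alpha\in\mathsf R/\pm1$, are distinct. They are exactly the proper members which are not contained in the sum of the other proper members.

For $\alpha\ne\pm\beta$ in $\mathsf R$, we claim that
\[
(\alpha,\beta)\ne0\iff G_\alpha\cap G_\beta\subset\sum_{\gamma\in\mathsf R\setminus\{\pm\alpha,\pm\beta\}}G_\gamma .
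\]
If $(\alpha,\beta)=0$, a product of four variables of degrees $\alpha,-\alpha,\beta,-\beta$ lies in $G_\alpha\cap G_\beta$ and in no other $G_\gamma$. Conversely, suppose that a monomial lies in $G_\alpha\cap G_\beta$ and in no other $G_\gamma$. Its variables have degrees in $\{\pm\alpha,\pm\beta\}$, and all four degrees occur, because $\alpha$ and $\beta$ are linearly independent. So it has divisors of degrees $\alpha+\beta$ and $\alpha-\beta$. Neither of these can be a root, whence $(\alpha,\beta)=0$.

We have thus recovered the graph on $\mathsf R/\pm1$ whose edges are the non-orthogonal pairs. Let $r$ and $h$ be the rank and the Coxeter number of $\Delta_0(\g)$. Each connected component of the graph has $rh/2$ vertices, all of valency $2h-4$. This determines $(r,h)$, and these pairs are distinct for the irreducible simply-laced root systems.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
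Corollary \ref{cor:if} shows that (a) implies (b) and (c), which imply (d) and (e) respectively. By Lemma \ref{lem:unit}, an equivalence as in (d) or (e) preserves the principal block. So it implies (a), by Theorem \ref{thm:converse}.
\end{proof}

\section{Proof of Theorem \ref{thm:ext}}\label{sec:proof}

\subsection{Strategy of the proof}
Fix $f\in\cH_{n-1}(\DD,\DD')$ and put $\cO=\cO_n$. For an increasing word $w$ of length $n$, condition (H2) prescribes $f_w$ modulo a submodule of $V'_w$. We first show that these prescriptions are consistent. This can be checked at primes of height at most two. We then lift them, using projectivity over a quiver Hecke algebra. Finally we transport the lift to all other words by R-matrices, and check its regularity at primes of height one.

Let $w=(a_1,\dots,a_n)$ be a word, and call $1,\dots,n$ its \emph{strands}. For an ordering $\pi$ of the strands, let $V_\pi$ be the completed tensor product of the $L_{a_s}(x_s)$ in that order. Up to renaming the variables, it is the module attached to a rearrangement of $w$. By (R1), the R-matrices identify all the $V_\pi$ over the fraction field of $\cO$. We view them as lattices in one vector space.

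A prime ideal $\fq\subset\cO$ divides the strands into \emph{clusters}: $s$ and $t$ are in the same cluster if $x_s-x_t\in\fq$. R-matrices between different clusters are invertible over $\cO_\fq$. This gives the first of the following facts, and the second follows from (R4).
\begin{enumerate}[label=\rm(L\arabic*)]
\item The localization $V_{\pi,\fq}$ depends only on the orderings which $\pi$ induces on the clusters.
\item Exchanging neighbours $s,t$ with $\de_{a_sa_t}=0$ multiplies $V_\pi$ by a power of $x_s-x_t$. The power is the same for $\DD$ and $\DD'$.
\end{enumerate}

Call $(s,t)$ a \emph{dual pair} if $a_t=a_s^+$. Put $\fp_{st}=(x_s-x_t)$, and let $\kappa_{st}$ be its residue field. Let $N_{st}$ be the tensor product of the other $n-2$ strands, with scalars extended to $\kappa_{st}$. The R-matrices make it independent of the order of these strands.

If $s$ precedes $t$ in $\pi$, we may move $s$ immediately in front of $t$ by (L1), and evaluate. This gives a surjection
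\[
\ep_{st}\colon V_{\pi,\fp_{st}}\to N_{st}.
\]
It does not depend on the choices, since by (R1) and (R2) moving a strand across the pair commutes with evaluation. By \eqref{eq:ses},
\begin{equation}\label{eq:ker}
\ker\ep_{st}=(x_s-x_t)V_{\pi',\fp_{st}}\qquad\text{if $t$ precedes $s$ in $\pi'$.}
\end{equation}

The given $f$ induces maps $f\colon N_{st}\to N'_{st}$. For a family of maps on words of length $n$ satisfying (H1), condition (H2) is equivalent to
\begin{equation}\label{eq:H2}
\ep'_{st}f_w=f\ep_{st}\quad\text{for all increasing $w$ and all dual pairs $(s,t)$.}
\end{equation}

\subsection{Gluing the evaluations}
Let $w$ be increasing. Put $N_w=\bigoplus N_{st}$, the sum being over the dual pairs, and $\ep=(\ep_{st})\colon V_w\to N_w$. Let $\bar w$ be the decreasing word obtained by reversing the order of the levels, keeping the order within each level.

\begin{lemma}\label{lem:kernel}
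A product of maps $r_{ab}$ identifies $V_{\bar w}$ with $\ker\ep$. In particular, the $\cO$-module $\ep(V_w)$ has projective dimension at most one.
\end{lemma}

\begin{proof}
Let $P\subset V_w$ be the image of $V_{\bar w}$ under the product which crosses each pair of strands of different levels once. The only non-invertible factors come from dual pairs. So, for a prime $\fp$ of height one, $P_\fp=V_{w,\fp}$ unless $\fp=\fp_{st}$ for a dual pair. In that case $P_\fp=\ker\ep_{st}$ by \eqref{eq:ker}. As $P$ is free, it is the intersection of these localizations.
\end{proof}

\begin{lemma}\label{lem:glue}
We have $f\ep(V_w)\subset\ep'(V'_w)$ in $N'_w$.
\end{lemma}

\begin{proof}
Put $M'=\ep'(V'_w)$, and let $\fq$ be a prime of height at least three. By Lemma \ref{lem:kernel}, $M'_\fq$ is zero or has depth at least two, so $\Ext^1_{\cO_\fq}(\cO_\fq/\fq\cO_\fq,M'_\fq)=0$. Moreover $\fq$ is not associated with $N'_w$. Hence it is not associated with $N'_w/M'$. It is therefore enough to prove the inclusion after localizing at a prime $\fq$ of height at most two.

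The non-trivial clusters of such a prime are one triple, or at most two pairs. Only the dual pairs inside clusters contribute to $(N'_w)_\fq$. By (L1), we may replace $w$ by an ordering $\pi$ in which each cluster is consecutive and ordered as in $w$. If no cluster contains a dual pair, there is nothing to prove. There remain four cases. In each we prove the inclusion for the contributing summands before localizing.

\smallskip\noindent
\textbf{(One dual pair $(s,t)$.)}
If a third strand lies between $s$ and $t$, its letter has the level of $a_s$ or of $a_t$, and differs from both. So it has $\de=0$ with one of them, and by (L2) we can move it out. We may thus assume that $s$ and $t$ are neighbours. Then $\ep'_{st}$ maps $V'_\pi$ onto $L'_{\hat w}\otimes\cO/\fp_{st}$, where $\hat w$ is the remaining word. This module contains $f\ep_{st}(V_\pi)$.

\smallskip\noindent
\textbf{(Two disjoint dual pairs.)}
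The two evaluations act on different tensor factors. For surjections $X\to\bar X$ and $Y\to\bar Y$, the image of $X\otimes Y$ in $(\bar X\otimes Y)\oplus(X\otimes\bar Y)$ is the fibre product over $\bar X\otimes\bar Y$. So the image of $V'_\pi$ consists of the pairs which agree after evaluating the remaining dual pair. For $v\in V_\pi$, the two components of $f\ep(v)$ agree in this sense, by (H2) for words of length $n-2$.

\smallskip\noindent
\textbf{(A triple with letters $(a,a,a^+)$ or $(a,a^+,a^+)$.)}
The two cases are symmetric, and we treat the first. Number the strands $1,2,3$. Deleting either dual pair leaves the same word $\hat w$. The evaluations $\ep'_{23}$ and $\ep'_{13}$ take values in $L'_{\hat w}\otimes\cO/(x_2-x_3)$ and $L'_{\hat w}\otimes\cO/(x_1-x_3)$. They agree modulo $(x_1-x_3,x_2-x_3)$, because $R'_{aa}$ is the identity at $x_1=x_2$. So together they map $V'_\pi$ to the fibre product, which is
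\[
L'_{\hat w}\otimes\cO/\bigl((x_1-x_3)(x_2-x_3)\bigr).
\]
This map is surjective modulo the maximal ideal, hence surjective. The same agreement holds for $\ep_{23}$ and $\ep_{13}$. Now $f$ acts on the two components by the same matrix $f_{\hat w}$, written with $x_1$ in one and with $x_2$ in the other. So $f\ep(V_\pi)$ lies in the fibre product.

\smallskip\noindent
\textbf{(A triple with letters $(a,a^+,a^{++})$.)}
On these three strands, modulo the maximal ideal, the two evaluations give a homomorphism of $U_q'(\g')$-modules
\[
L'_a\otimes L'_{a^+}\otimes L'_{a^{++}}\to L'_{a^{++}}\oplus L'_a .
\]
Both components are surjective. The two simple modules are not isomorphic, since they have different values of $\de$ with $L'_{a^{+++}}$. So the homomorphism is surjective. By Nakayama's lemma, $V'_\pi$ maps onto the direct sum of the targets of the two evaluations, and this sum contains $f\ep(V_\pi)$.
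\end{proof}

\subsection{Lifting}
Fix a multiset $\gamma$ of $n$ letters, and let $n_k$ be the number of them of level $k$. Put
\[
T=\bigoplus_wV_w,\qquad N=\bigoplus_wN_w,\qquad \mathfrak S=\prod_k\mathfrak S_{n_k},
\]
where $w$ runs over the increasing words with content $\gamma$. For positions $s,s+1$ of the same level, define an operator on $V_w\subset T$ by
\[
\tau_s=\begin{cases} r_{a_sa_{s+1}}\text{ in positions }s,s+1&\text{if }a_s\ne a_{s+1},\\ (x_s-x_{s+1})^{-1}(R_s-1)&\text{if }a_s=a_{s+1}.\end{cases}
\]
The second operator preserves $V_w$ by (R3).

By (R1), the $R_s$ generate an action of $\mathfrak S$ over the fraction field. So, as in \cite[Section 3]{KKK}, the $\tau_s$, the ring $\cO$ and the projections onto the $V_w$ make $T$ a module over a completed quiver Hecke algebra $A$. It is the completed tensor product, over the levels, of quiver Hecke algebras of finite simply-laced type, with polynomials $Q_{ab}(x,y)=\pm(x-y)^{\de_{ab}}$ for $a\ne b$. By (R4), the same algebra $A$ acts on $T'$.

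The $A$-module $T$ is projective; compare \cite[Section 3]{KKK}. Indeed, $A$ and $T$ are free of finite rank over the central subring $\cO^{\mathfrak S}$, which is a power series ring in $n$ variables. Let $\mathfrak m$ be its maximal ideal. Then $\pd_A(T/\mathfrak mT)=\pd_AT+n$. A quiver Hecke algebra of finite type has global dimension equal to the height of its weight \cite[Theorem 4.7]{Mc}. So $A$ has global dimension at most $n$, and $\pd_AT=0$.

The group $\mathfrak S$ also acts on $N$, by renaming strands and applying R-matrices. The difference of two variables of the same level is invertible on $N$. So the same formulas make $N$ an $A$-module. The map $\ep\colon T\to N$ is $A$-linear because $\ep_{st}$ does not depend on the ordering. The map $f\colon N\to N'$ is $A$-linear by (H1) for words of length $n-2$.

By Lemma \ref{lem:glue} and the projectivity of $T$, there is an $A$-linear map
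\begin{equation}\label{eq:g}
g\colon T\to T'\qquad\text{with}\qquad\ep'g=f\ep .
\end{equation}

Let $g$ be any such map. Its components $g_w$ commute with $\mathfrak S$. Hence they extend uniquely, over the fraction field, to a family satisfying (H1) on all words with content $\gamma$. We claim that this family is regular, that is, $g_w(V_\pi)\subset V'_\pi$ for every increasing $w$ and every ordering $\pi$.

This holds for increasing orderings. Since $V'_\pi$ is free, it suffices to check the general case at a prime $\fp$ of height one. By (L1), we may assume that $\fp=(x_s-x_t)$, where $s$ precedes $t$ in $w$ and follows $t$ in $\pi$.
\begin{itemize}
\item If $s$ and $t$ have the same level, then $V_{\pi,\fp}$ is the localization of the lattice of an increasing ordering.
\item If their levels differ and $(s,t)$ is not a dual pair, then $\de_{a_sa_t}=0$, and (L1) and (L2) apply.
\item If $(s,t)$ is a dual pair, then \eqref{eq:g} shows that $g_w$ maps $\ker\ep_{st}$ into $\ker\ep'_{st}$, and \eqref{eq:ker} applies.
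\end{itemize}
This proves the claim. The family satisfies (H2), by \eqref{eq:H2} and \eqref{eq:g}. Doing this for every $\gamma$, we obtain an extension of $f$ to $\cH_n(\DD,\DD')$. This proves Theorem \ref{thm:ext}(i).

Conversely, every extension of $f$ restricts, for each $\gamma$, to an $A$-linear map satisfying \eqref{eq:g}, and is determined by these restrictions. Taking $\DD'=\DD$ and $f=0$, we get
\[
I_n=\prod_\gamma\Hom_A(T,\ker\ep),
\]
where $A$, $T$ and $\ep$ depend on $\gamma$, and $\cH_n$ acts through $\ker\ep$. Since $T$ is finitely generated and projective, each factor is a direct summand of a finite direct sum of copies of $\ker\ep$. Elements of $\cH_n$ commute with the maps $r_{ab}$. So Lemma \ref{lem:kernel} identifies $\ker\ep$ with $\bigoplus_wV_{\bar w}$ as an $\cH_n$-module. All these identifications are continuous bijections of linearly compact spaces, hence homeomorphisms. This proves Theorem \ref{thm:ext}(ii). \qed

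\end{document}
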